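\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmrk}[thm]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\abs}[1]{\left\vert{#1}\right\vert}

\title{Sub-Riemannian Length Minimizers Are Smooth on an Open Dense Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} We prove that every length minimizer in a $C^\infty$ sub-Riemannian manifold is of class $C^\infty$ on an open dense set of times. This extends Sussmann's regularity theorem from real-analytic to smooth structures. There is no restriction on rank, step or dimension, and H\"ormander's condition is needed at only one point of the curve. The proof produces a calibration along the curve by showing that the constraints which obstruct it are too flat to affect the length. A second calibration argument gives minimizers with a dense set of corners, both when H\"ormander's condition fails along the whole curve and when the vector fields have only finitely many derivatives.

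\section{Introduction}

We study the regularity of shortest curves subject to a nonholonomic constraint. Let $X_1,\dots,X_m$ be smooth vector fields on a manifold $M$, where smooth always means $C^\infty$. For $q_0,q_1\in M$ the problem is
\begin{equation}\label{dist}
d(q_0,q_1):=\inf\int_0^T\abs{u(t)}\,dt,
\end{equation}
the infimum being taken over all $T\geq0$ and all Lipschitz curves $\gamma:[0,T]\to M$ from $q_0$ to $q_1$ that satisfy
\begin{equation}\label{horiz}
\dot\gamma=\sum_{i=1}^m u_i\,X_i(\gamma)\quad\mbox{a.e.}
\end{equation}
for a bounded measurable control $u:[0,T]\to\R^m$. We call $\gamma$ a \emph{minimizer} if it attains the infimum with $\abs{u}=1$ a.e., so minimizers are always parametrized by arclength. \emph{H\"ormander's condition} holds at $q$ if the $X_i$ and their iterated brackets span $T_qM$. When it holds at every point, $M$ is a sub-Riemannian manifold. We do not ask the $X_i$ to be independent, so structures of varying rank are included, cf.\ \cite{ABB}.

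The difficulty lies in the abnormal minimizers, discovered by Montgomery \cite{Mo1}, for which the Lagrange multiplier rule degenerates. Their regularity is a central question of the subject, see \cite[Section 10.1]{Mo2} and \cite{A,Mon}. In general it is known that minimizers have no corners \cite{HL1,LM}, that one of their blow-ups at each point is a line \cite{HL2,MPV}, and that their velocity is H\"older continuous in an integral sense \cite{LZ}. More is true under restrictions on the rank, step or dimension, for generic distributions, or under nondegeneracy assumptions on the curve; see for instance \cite{BCJPS,BFPR,Bo,CJT,LS}. However, smoothness can fail, both at an endpoint \cite{CJMRSSS} and at interior times \cite{CLN,RSS}. A general smoothness theorem must therefore allow an exceptional set.

The closest earlier result is due to Sussmann \cite{Su}, see also \cite{BPR}: for a \emph{real-analytic} structure, every minimizer is analytic on an open dense set of times. The proof depends on stratifications of analytic sets. For a general smooth structure it has not been known, as far as we are aware, whether a minimizer must be of class $C^1$ on even one interval. The two categories really differ. If $R(x,y)\geq0$ is a smooth function whose zero set is an arbitrary Lipschitz graph, then the fields
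\[
\partial_x+\big(R(x,y)+z^2\big)\partial_\tau,\qquad \partial_y,\qquad \partial_z
\]
satisfy H\"ormander's condition on all of $\R^4$, and that graph, placed in $\{z=\tau=0\}$, is an abnormal curve. We also recall that the Sard conjecture has recently been disproved with a smooth, non-analytic distribution \cite{LRT}.

Our main result, Theorem \ref{main}, settles the smooth case: \emph{if H\"ormander's condition holds at one point of a minimizer, then the minimizer is smooth on an open dense set of times.} In particular this applies to every geodesic of every smooth sub-Riemannian manifold.

The approach has parallels in the work of Alama, Bronsard, Contreras, Dadok and Sternberg \cite{ABCDS} on curves of least degenerate length enclosing a given area. They combine the form defining the constraint with an exact form to obtain a calibration, and the case of equality in the calibration inequality identifies the minimizer as an integral curve of a vector field. They also observe \cite[Section 2.2]{ABCDS} that when the degeneracy is too strong, small loops meet the constraint at negligible cost, so that it ceases to influence the infimum. In our setting, constraints that can be restored at negligible cost are discarded, and what remains admits a calibration.

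The plane gives a simple illustration. Suppose $\gamma$ is shortest among planar curves with given endpoints and a given value of $\int_\gamma\omega_0$, where $d\omega_0=\varrho\,dx\wedge dy$, and consider an arc of $\gamma$. If $\varrho$ does not vanish identically on the arc, the curvature is a constant multiple of $\varrho$ and the arc is smooth. If $\varrho$ vanishes there but one of its derivatives does not, then part of the arc lies in a regular level curve of $\varrho$ or of a derivative of $\varrho$. The remaining case is that $\varrho$ vanishes to infinite order on the arc, which says nothing about its shape. But then a displacement of size $\e$ changes $\int_\gamma\omega_0$ by only $O(\e^n)$, for every $n$. If $\varrho$ vanishes to finite order $l$ at some other point of $\gamma$, a loop of length $O(\e^{n/(l+2)})$ placed there repairs the constraint. The first variation of length must then vanish without any constraint, and the arc is a segment.

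Section 2 develops this alternative for arbitrary systems. Following Sussmann, we pass to cotangent bundles and use the relations satisfied by the curve to lower the number of controls. In the smooth category the resulting system need not be bracket generating on any submanifold containing the curve, which is where the analytic argument stops. The new step is Proposition \ref{flat}: once the number of controls cannot be lowered, every infinitesimal variation with fixed endpoints comes from a true variation whose endpoint is fixed to infinite order. In Section 3 we remove the remaining error by a short correcting path, in the spirit of \cite{HL1,LM}, and apply the theorem to isoperimetric problems.

In Section 4 we use a calibration in the usual direction, to prove minimality, and show that neither hypothesis can be dropped. Theorem \ref{corners} gives smooth vector fields on $\R^4$, satisfying H\"ormander's condition off a Lipschitz hypersurface, with a minimizer in that hypersurface which has a dense set of corners. For analytic fields this cannot happen. Theorem \ref{finite} gives the same behavior for bracket generating fields of class $C^r$, for each finite $r$.

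We make no claim about the exceptional set beyond its being closed and nowhere dense. The examples also raise two questions. How many derivatives of the vector fields suffice, for a given step, rank and dimension? And is H\"ormander's condition needed at all for distributions of corank one?

\section{Calibrated curves via reduction of rank}

This section contains the local part of the argument. We first isolate a condition that yields a calibration along a curve. We then attach to a solution of \eqref{horiz} a system with as few controls as possible, and show that the constraints left in that system are flat. Minimality of the curve plays no role until Section 3.

\subsection{The case of a calibrated curve}

Let $Y_1,\dots,Y_k$ be smooth vector fields on an open set $S\subset\R^N$. We write $[Y,Z]=DZ\,Y-DY\,Z$, denote by $\fL$ the Lie algebra generated by the $Y_i$, and set $\fL(z):=\{Z(z):Z\in\fL\}$. Fix a Lipschitz curve $\xi:[a,b]\to S$ and a measurable control $v$ with
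\begin{equation}\label{xi}
\dot\xi=\sum_{i=1}^k v_i\,Y_i(\xi),\qquad \abs{v}=1\quad\mbox{a.e.}
\end{equation}
For $w$ close to $v$ in $L^\infty([a,b];\R^k)$, let $\xi^w$ be the trajectory with control $w$ starting at $\xi(a)$. By standard ODE theory, on a finite-dimensional affine family of controls $\xi^w(t)$ depends smoothly on the parameters, and its derivatives are found by differentiating the equation. Thus the derivative of $\xi^w(b)$ at $v$ in the direction $\phi\in L^\infty$ is $\mD\phi:=\eta(b)$, where
\[
\dot\eta=\sum_i v_i\,DY_i(\xi)\,\eta+\sum_i\phi_i\,Y_i(\xi),\qquad \eta(a)=0.
\]

On $S\times\R^N$ we introduce the functions $h_Z(z,p):=p\cdot Z(z)$ and $h_i:=h_{Y_i}$, along with the vector fields $\hat Y_i(z,p):=\big(Y_i(z),-DY_i(z)^Tp\big)$. For every smooth field $Z$ one has
\begin{equation}\label{poisson}
\hat Y_i\,h_Z=h_{[Y_i,Z]}.
\end{equation}
We call $p:[a,b]\to\R^N$ an \emph{adjoint curve} if $(\xi,p)$ is a trajectory of the $\hat Y_i$ with control $v$. The equation for $p$ is linear, so $p(b)$ can be prescribed at will. Differentiating $p\cdot\eta$ gives
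\begin{equation}\label{dual}
p(b)\cdot\mD\phi=\int_a^b\sum_i\phi_i\,h_i(\xi,p)\,dt.
\end{equation}

\begin{defn}
An adjoint curve $p$ calibrates $\xi$ if, for a.e.\ $t$,
\begin{equation}\label{calib}
\sum_i w_i\,h_i\big(\xi(t),p(t)\big)\leq\abs{w}\quad\mbox{for all }w\in\R^k,\quad\mbox{with equality for }w=v(t).
\end{equation}
\end{defn}

This is the usual notion of a normal extremal, written as a calibration inequality along the curve. As in \cite{ABCDS}, the case of equality supplies a differential equation.

\begin{lemma}\label{callemma}
If $\int_a^b v\cdot\phi\,dt=0$ for every $\phi\in\ker\mD$, then $\xi$ is calibrated by an adjoint curve and is smooth on $[a,b]$.
\end{lemma}

\begin{proof}
Since $\mD$ takes values in $\R^N$, a linear functional vanishing on its kernel has the form $\phi\mapsto p_b\cdot\mD\phi$ for some $p_b\in\R^N$. Let $p$ be the adjoint curve with $p(b)=p_b$. By \eqref{dual} we have $h_i(\xi,p)=v_i$ a.e., which is equivalent to \eqref{calib}. Hence $(\xi,p)$ is an integral curve of the smooth vector field $\sum_i h_i\hat Y_i$.
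\end{proof}

\subsection{Reductions of least rank}

Now let $\gamma:[0,T]\to M$ satisfy \eqref{horiz} with $\abs{u}=1$ a.e. All intervals below have positive length.

\begin{defn}\label{reddef}
A reduction of $\gamma$ of rank $k\geq1$ over a compact interval $J=[a,b]\subset[0,T]$ consists of
\begin{enumerate}
\item[(i)] an open set $S$ in some $\R^N$, a smooth map $\pi:S\to M$, and smooth vector fields $Y_1,\dots,Y_k$ on $S$;
\item[(ii)] a smooth map $A$ from $S$ to the $m\times k$ matrices with orthonormal columns, such that
\[
d\pi_z\big(Y_i(z)\big)=\sum_{j=1}^m A_{ji}(z)\,X_j(\pi(z))\quad\mbox{for all }z\in S\mbox{ and all }i;
\]
\item[(iii)] a pair $(\xi,v)$ satisfying \eqref{xi} on $J$, with $\pi\circ\xi=\gamma$.
\end{enumerate}
\end{defn}

By (ii), \emph{every} trajectory of the $Y_i$ with control $w$ projects to a solution of \eqref{horiz} with control $Aw$, and $\abs{Aw}=\abs{w}$. Note that $N$ may be much larger than the dimension of $M$, and that the $Y_i$ are not assumed to generate anything.

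Fix an interval $I\subset[0,T]$. A coordinate chart provides a reduction of rank $m$ over some subinterval of $I$. Among all reductions over all subintervals of $I$ there is therefore one of least rank, and we call any such reduction \emph{minimal}. A minimal reduction remains minimal if we shrink $J$, or shrink $S$ to a neighborhood of $\xi(J)$. For a given reduction we put
\[
\mI:=\{f\in C^\infty(S):\ f=0\ \mbox{on}\ \xi(J)\}.
\]

The next two lemmas are modeled on the induction on the rank in \cite{Su}. We treat one function at a time, so no stratification is required.

\begin{lemma}\label{ideal}
In a minimal reduction, $Zf\in\mI$ for every $f\in\mI$ and every $Z\in\fL$.
\end{lemma}

\begin{proof}
The vector fields that preserve $\mI$ form a Lie algebra, so it suffices to treat $Z=Y_i$. Let $f\in\mI$ and $g:=(Y_1f,\dots,Y_kf)$. Differentiating $f(\xi(t))=0$ gives $g(\xi)\cdot v=0$ a.e.

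Suppose that $g(\xi(t_0))\neq0$ for some $t_0\in J$. Then $k\geq2$, because $\abs{v}=1$. On a neighborhood $S'$ of $\xi(t_0)$ choose a smooth $k\times(k-1)$ matrix $O$ whose columns form an orthonormal basis of $g^\perp$, and let $J'\subset J$ be a compact interval with $\xi(J')\subset S'$. Set
\[
Y_l':=\sum_iO_{il}Y_i,\qquad A':=AO,\qquad v':=O(\xi)^Tv.
\]
Since $v\perp g(\xi)$, we have $O(\xi)v'=v$ and $\abs{v'}=1$ a.e.\ on $J'$. These data form a reduction of rank $k-1$ over $J'$, contrary to minimality.
\end{proof}

\begin{lemma}\label{range}
In a minimal reduction over $[a,b]$, the range of $\mD$ contains $\fL(\xi(b))$.
\end{lemma}

\begin{proof}
Let $p$ be an adjoint curve with $p(b)$ orthogonal to the range of $\mD$. By \eqref{dual} and continuity, every $h_j$ vanishes along $(\xi,p)$. Now the set $S\times\R^N$, the fields $\hat Y_i$, the curve $(\xi,p)$ and the control $v$ form another reduction of rank $k$, with $\pi$ and $A$ taken independent of $p$. This reduction is also minimal. Applying Lemma \ref{ideal} to it repeatedly and using \eqref{poisson}, we find that $h_Z$ vanishes along $(\xi,p)$ for every bracket
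\[
Z=[Y_{i_1},[Y_{i_2},\dots,[Y_{i_l},Y_j]\dots]].
\]
These brackets and the $Y_j$ span $\fL$. Hence $p(b)$ is orthogonal to $\fL(\xi(b))$, and the lemma follows.
\end{proof}

\subsection{Flatness of the remaining constraints}

Take a minimal reduction and a time $t_0\in J$ at which $\dim\fL(\xi(t))$ attains its largest value $\ell$. Choose $Z_1,\dots,Z_\ell\in\fL$ that are independent at $\xi(t_0)$. After shrinking $S$ and $J$ we may assume that
\begin{equation}\label{frame}
\mbox{$Z_1,\dots,Z_\ell$ are independent on $S$ and span $\fL(\xi(t))$ for every $t\in J$.}
\end{equation}
If the fields were analytic, Nagano's theorem \cite{Na} would give an $\ell$-dimensional leaf containing all trajectories from $\xi(a)$, and Lemma \ref{range} would say that $w\mapsto\xi^w(b)$ is a submersion into that leaf. For smooth fields there may be no such leaf, since the dimension of $\fL(z)$ may jump arbitrarily close to the curve. The following substitute is all we need.

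\begin{prop}\label{flat}
Consider a minimal reduction over $J=[a,b]$ that satisfies \eqref{frame}. For every $\phi\in\ker\mD$ there are controls $w_\e=v+\e\phi+O(\e^2)$ in $L^\infty$, defined for small $\abs{\e}$, such that
\begin{equation}\label{flatend}
\abs{\xi^{w_\e}(b)-\xi(b)}=O(\abs{\e}^n)\quad\mbox{for every }n.
\end{equation}
\end{prop}

\begin{proof}
We fix $\ell$ coordinates of the endpoint exactly and then show that the others follow.

\medskip\noindent 1. Choice of the controls.

Let $\Pi$ be the orthogonal projection of $\R^N$ onto $\fL(\xi(b))$. By Lemma \ref{range} there are $\psi_1,\dots,\psi_\ell\in L^\infty$ with $\mD\psi_l=Z_l(\xi(b))$. Consider the smooth map
\[
(\e,\lambda)\mapsto\Pi\big(\xi^{w}(b)-\xi(b)\big),\qquad w=v+\e\phi+\sum_l\lambda_l\psi_l.
\]
At the origin it vanishes, its derivative in $\e$ is zero, and its derivative in $\lambda$ is an isomorphism onto $\fL(\xi(b))$. The implicit function theorem gives a smooth $\lambda(\e)=O(\e^2)$ such that the corresponding controls $w_\e$ and trajectories $\xi_\e:=\xi^{w_\e}$ satisfy
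\begin{equation}\label{fixed}
\Pi\,\xi_\e(b)=\Pi\,\xi(b).
\end{equation}
We restrict $\e$ to a small compact interval about $0$, so that all the curves $\xi_\e$ lie in one compact subset of $S$.

\medskip\noindent 2. Decomposition of the variation.

Projecting orthogonally onto the span of the $Z_j$ at each point of $S$, we write
\begin{equation}\label{split}
Y_i=\sum_jc_i^jZ_j+R_i,\qquad [Y_i,Z_l]=\sum_jc_{il}^jZ_j+R_{il},
\end{equation}
with smooth coefficients and remainders. By \eqref{frame}, all components of the fields $R_i$ and $R_{il}$ belong to $\mI$.

Abbreviate $w=w_\e$ and $w'=\partial_\e w_\e$, and evaluate all fields and coefficients at $\xi_\e(t)$. The variation $\eta:=\partial_\e\xi_\e$ solves
\[
\dot\eta=\sum_iw_i\,DY_i\,\eta+\sum_iw_i'\,Y_i,\qquad\eta(a)=0.
\]
Let $\alpha=(\alpha_1,\dots,\alpha_\ell)$ solve the linear system
\[
\dot\alpha_j+\sum_{i,l}w_i\,c_{il}^j\,\alpha_l=\sum_iw_i'\,c_i^j,\qquad\alpha(a)=0.
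\]
Then $\alpha$ is bounded uniformly in $t$ and $\e$. Define $\rho$ by
\begin{equation}\label{eta}
\eta=\sum_l\alpha_lZ_l+\rho.
\end{equation}
Along $\xi_\e$ we have $\frac{d}{dt}Z_l=\sum_iw_i\big(DY_i\,Z_l+[Y_i,Z_l]\big)$. Together with \eqref{split}, this gives
\begin{equation}\label{rho}
\dot\rho=\sum_iw_i\,DY_i\,\rho+\sum_iw_i'\,R_i-\sum_{i,l}w_i\,\alpha_l\,R_{il},\qquad\rho(a)=0.
\end{equation}

\medskip\noindent 3. Improvement of the order of vanishing.

We claim that for every integer $n\geq0$,
\begin{equation}\label{induct}
\max_{t\in J}\abs{f(\xi_\e(t))}=O(\abs{\e}^n)\quad\mbox{for each }f\in\mI,
\end{equation}
with a constant that may depend on $f$ and $n$. For $n=0$ this is clear. Assume it for some $n$. It applies to the components of $R_i$ and $R_{il}$, so \eqref{rho} and Gronwall's inequality yield
\begin{equation}\label{rhosmall}
\max_{t\in J}\abs{\rho(t)}=O(\abs{\e}^n).
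\end{equation}
Let $f\in\mI$. By Lemma \ref{ideal}, each $Z_lf$ is in $\mI$, so \eqref{induct} applies to it as well. From \eqref{eta} we obtain, uniformly in $t$,
\[
\partial_\e\,f(\xi_\e(t))=\sum_l\alpha_l\,(Z_lf)(\xi_\e(t))+Df(\xi_\e(t))\,\rho=O(\abs{\e}^n).
\]
Since $f(\xi_0(t))=0$, integration in $\e$ gives \eqref{induct} with $n+1$ in place of $n$. This proves the claim, and with it \eqref{rhosmall}, for every $n$.

\medskip\noindent 4. The endpoint.

Differentiating \eqref{fixed} gives $\Pi\,\eta(b)=0$. By \eqref{eta} and \eqref{rhosmall},
\[
\sum_l\alpha_l(b)\,\Pi Z_l(\xi_\e(b))=O(\abs{\e}^n).
\]
The vectors $\Pi Z_l(\xi_\e(b))$ are independent at $\e=0$, hence uniformly so for small $\e$. Therefore $\alpha(b)=O(\abs{\e}^n)$, and so $\eta(b)=O(\abs{\e}^n)$. A last integration in $\e$ proves \eqref{flatend}.
\end{proof}

\section{The regularity problem for smooth structures}

\subsection{Smoothness on an open dense set}

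We now return to the original vector fields, which are able to correct the error in \eqref{flatend}. We use the following standard form of the Chow--Rashevskii theorem, see \cite{Je,NSW}. If the brackets of $X_1,\dots,X_m$ of length at most $s$ span $T_qM$, then in any chart around $q$ there is a constant $C$ such that
\begin{equation}\label{holder}
d(q',q)\leq C\abs{q'-q}^{1/s}\quad\mbox{for all $q'$ near $q$.}
\end{equation}

\begin{thm}\label{main}
Let $X_1,\dots,X_m$ be smooth vector fields on $M$ and let $\gamma:[0,T]\to M$ be a minimizer. Assume that H\"ormander's condition holds at $\gamma(t_*)$ for some $t_*\in[0,T]$. Then $\gamma$ is of class $C^\infty$ on an open dense subset of $[0,T]$.
\end{thm}

\begin{rmrk}\label{analytic}
If $M$ and the $X_i$ are real analytic, one may require the maps and vector fields in Definition \ref{reddef} to be analytic and let $\mI$ consist of analytic functions. Every construction in Section 2 preserves analyticity, so the same proof recovers Sussmann's theorem without any use of subanalytic geometry. In that setting H\"ormander's condition is no restriction, since by \cite{Na} it holds on the orbit containing $\gamma$.
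\end{rmrk}

\begin{proof}[Proof of Theorem \ref{main}]
The set of times near which $\gamma$ is smooth is open, so we must show that it meets every interval $I\subset[0,T]$. Shrinking $I$ and reversing $\gamma$ if necessary, we may assume that $I\subset[0,t_*]$. Choose a minimal reduction over $J=[a,b]\subset I$ that satisfies \eqref{frame}. Let $\phi\in\ker\mD$ and let $w_\e$ be given by Proposition \ref{flat}.

We build a competitor as follows. Follow $\gamma$ on $[0,a]$ and $\pi\circ\xi^{w_\e}$ on $[a,b]$. By Definition \ref{reddef}(ii), the cost of this second piece is
\[
\int_a^b\abs{w_\e}\,dt=(b-a)+\e\int_a^bv\cdot\phi\,dt+O(\e^2),
\]
where we used $\abs{v}=1$. Then continue on $[b,t_*]$ with the original control $u$. The flow of $\sum_iu_i(t)X_i$ from time $b$ to time $t_*$ is defined and Lipschitz near $\gamma(b)$. By \eqref{flatend} we therefore arrive at a point $q_\e$ with
\[
\abs{q_\e-\gamma(t_*)}=O(\abs{\e}^{2s}),
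\]
where $s$ is as in \eqref{holder} for $q=\gamma(t_*)$. It follows that $d(q_\e,\gamma(t_*))=O(\e^2)$. Join $q_\e$ to $\gamma(t_*)$ at this cost and follow $\gamma$ to its end.

Since $\gamma$ is a minimizer, we conclude that
\[
T\leq T+\e\int_a^bv\cdot\phi\,dt+O(\e^2)
\]
for all small $\e$ of either sign. Thus $\int_a^bv\cdot\phi\,dt=0$ for every $\phi\in\ker\mD$. By Lemma \ref{callemma} the curve $\xi$ is calibrated and smooth, and so $\gamma=\pi\circ\xi$ is smooth on $J$.
\end{proof}

A geodesic is a curve whose sufficiently short arcs are minimizers. Applying the theorem to these arcs, we obtain:

\begin{cor}
In a smooth sub-Riemannian manifold, of constant or varying rank, every geodesic is of class $C^\infty$ on an open dense subset of its interval of definition.
\end{cor}

\subsection{Application to isoperimetric problems with degenerate densities}

The theorem takes a concrete form for problems with finitely many constraints of area type. Let $\Omega\subset\R^n$ be open, let $F:\Omega\to(0,\infty)$ be smooth, and let $\omega_1,\dots,\omega_l$ be smooth $1$-forms on $\Omega$. The densities $d\omega_j$ are allowed to vanish on arbitrary closed sets.

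\begin{cor}
Let $\gamma$ minimize $\int F(\gamma)\abs{\dot\gamma}\,dt$ among Lipschitz curves in $\Omega$ with the same endpoints and the same values of $\int\omega_1,\dots,\int\omega_l$, and parametrize it so that $F(\gamma)\abs{\dot\gamma}=1$. Assume that at some point of $\gamma$ no nontrivial linear combination of $d\omega_1,\dots,d\omega_l$, with constant coefficients, vanishes to infinite order. Then $\gamma$ is smooth on an open dense set of times.
\end{cor}

\begin{proof}
On $\Omega\times\R^l$ set $V_i:=\partial_{x_i}+\sum_j\omega_j(e_i)\,\partial_{\tau_j}$ and $X_i:=V_i/F$. The curve $\gamma$, together with the running integrals $\tau_j$ of the forms $\omega_j$, is a minimizer for the $X_i$. The iterated brackets of the $V_i$ include all the fields
\[
\sum_j\partial_x^\beta\big(d\omega_j(e_i,e_k)\big)\,\partial_{\tau_j},
\]
and by assumption these span the $\tau$-directions at the given point. Dividing the $V_i$ by $F$ does not affect H\"ormander's condition, so Theorem \ref{main} applies.
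\end{proof}

\section{Minimizers with a dense set of corners via calibrations}

In the proof of Theorem \ref{main}, the error to be corrected vanished to a higher order than the step. We now show that the conclusion can fail completely when this balance is lost. Both examples are isoperimetric problems whose densities vanish on a prescribed graph. As in \cite{ABCDS}, we compare a competitor with the graph by means of a $1$-form of norm one. The use of a nonnegative density to force a competitor to move backward goes back to Liu and Sussmann \cite{LS}, and is also central to \cite{CJMRSSS}.

\subsection{A calibration estimate}

Let $0<\kappa\leq1/64$, and let $\theta:\R\to\R$ vanish outside $[0,1]$ and have total variation at most $\kappa$. In particular $\abs{\theta}\leq\kappa$. Put
\[
f(x):=\int_0^x\tan\theta,\qquad P(x,y):=y-f(x),\qquad L:=\int_0^1\sec\theta.
\]
Then $P$ is $2$-Lipschitz, and $L<2$ is the length of the graph of $f$ over $[0,1]$. For example, if $\{x_j\}_{j\geq1}$ enumerates the rationals in $(0,1)$ and
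\begin{equation}\label{dense}
\theta=\frac\kappa2\sum_{j\geq1}2^{-j}\,{\bf 1}_{(x_j,1)},
\end{equation}
then the graph has a corner over every $x_j$.

\begin{lemma}\label{estimate}
Let $\sigma=(x,y,z):[0,T]\to\R^3$ be a Lipschitz curve of unit speed from $(0,0,0)$ to $(1,f(1),0)$, with $T\leq L$. Set $\delta:=\max_t\abs{P(x(t),y(t))}$. Then $\delta<2$ and $\max z^2\leq\delta$. Moreover:
\begin{enumerate}
\item[(i)] If $\delta=0$, then $\sigma$ is the arclength parametrization of the graph.
\item[(ii)] If $\delta>0$ and $g:[0,T]\to[0,\infty)$ is continuous with $\int_0^Tg\,\dot x\,dt=0$, then
\[
\min_{\{t:\,\abs{P}\geq\delta/2\}}g\;\leq\;128\,\kappa\,\max_{[0,T]}g.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $P$ is $2$-Lipschitz along $\sigma$ and vanishes at both ends, $\delta\leq T<2$. Let $B$ be the measure of the set of times at which $\dot x<1/2$.

The calibration is the form $\cos\theta\,dx+\sin\theta\,dy$. Because $x(t)$ need not be monotone, we evaluate its coefficients at
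\[
\bar x(t):=\min\Big\{1,\ \max_{[0,t]}x\Big\},
\]
a nondecreasing Lipschitz function running from $0$ to $1$. The total backward motion of $x$ is at most $B$, so $\abs{x-\bar x}\leq B$. Set
\[
\bar\sigma:=\big(\bar x,f(\bar x),0\big),\qquad e:=\big(\cos\theta(\bar x),\sin\theta(\bar x),0\big).
\]
A change of variables gives $\int_0^Te\cdot\dot{\bar\sigma}\,dt=L$. The function $e$ has total variation at most $\kappa$. The first two components of $\sigma-\bar\sigma$ vanish at both ends and have norm at most $\delta+2B$. Integrating by parts, we find $\int_0^T e\cdot\dot\sigma\,dt\geq L-\kappa(\delta+2B)$. As $T\leq L$, this yields
\begin{equation}\label{defect}
\frac12\int_0^T\abs{\dot\sigma-e}^2dt=\int_0^T(1-e\cdot\dot\sigma)\,dt\leq\kappa(\delta+2B).
\end{equation}
Where $\dot x<1/2$ we have $e\cdot\dot\sigma\leq\frac12+\kappa\leq\frac34$. Thus $B/4\leq\kappa(\delta+2B)$, and hence
\begin{equation}\label{back}
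B\leq8\kappa\delta\leq\delta/8.
\end{equation}
Returning to \eqref{defect}, we get $\int_0^T\dot z^2\,dt\leq4\kappa\delta$, so that $z^2\leq4T\kappa\delta\leq\delta$.

If $\delta=0$, then $z=0$ and $B=0$, so $\sigma$ runs monotonically along the graph. This is (i).

For (ii), let $g_0$ be the minimum in question. We have $\abs{P}\geq\delta/2$ on a time interval of length $\delta/4$. By \eqref{back}, $\dot x\geq1/2$ on a subset of that interval of measure at least $\delta/8$. Therefore
\[
0=\int_0^Tg\,\dot x\,dt\geq\frac{\delta}{16}\,g_0-B\max g\geq\frac\delta{16}\big(g_0-128\,\kappa\max g\big).\qedhere
\]
\end{proof}

The densities will be assembled from the following cutoffs. For $i\geq0$ put $r_i:=4^{-i}$, and let $\chi_i:\R^2\to[0,1]$ be the mollification, at radius $r_i/8$, of the indicator function of $\{\abs{P}\geq3r_i/4\}$. Then
\[
\chi_i=0\ \mbox{ where }\abs{P}<r_i/2,\qquad\chi_i=1\ \mbox{ where }\abs{P}\geq r_i,\qquad\abs{\partial^\beta\chi_i}\leq C_\beta\,r_i^{-\abs{\beta}}.
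\]
Given $\delta\in(0,2)$, define $j\geq1$ by $2r_j\leq\delta<8r_j$. Since $8r_j=r_{j-2}/2$ for $j\geq2$, we have
\begin{equation}\label{scale}
\chi_j=1\ \mbox{ on }\{\abs{P}\geq\delta/2\},\qquad\chi_i=0\ \mbox{ on }\{\abs{P}\leq\delta\}\ \mbox{ for all }i\leq j-2.
\end{equation}

\subsection{Failure of H\"ormander's condition along the curve}

To use Lemma \ref{estimate}(ii) at scale $\delta$, we need a density whose values on $\{\abs{P}\geq\delta/2\}$ are not much smaller than its maximum on $\{\abs{P}\leq\delta\}$. A single flat function cannot have this property at all scales. We therefore use two, which take turns.

\begin{thm}\label{corners}
Let $\kappa\leq10^{-4}$. There are smooth functions $R_1,R_2$ on $\R^2$ such that the vector fields
\[
X_1=\partial_x+R_1(x,y)\,\partial_{\tau_1}+R_2(x,y)\,\partial_{\tau_2},\qquad X_2=\partial_y
\]
on $\R^4$ have the following properties.
\begin{enumerate}
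\item[(i)] H\"ormander's condition holds wherever $y\neq f(x)$, and any two points are at finite distance.
\item[(ii)] The curve $x\mapsto(x,f(x),0,0)$, $0\leq x\leq1$, parametrized by arclength, is the unique minimizer between its endpoints.
\end{enumerate}
With $\theta$ as in \eqref{dense}, this minimizer is of class $C^1$ on no interval.
\end{thm}

\begin{proof}
For $\nu=1,2$ let
\[
Q_\nu:=\sum_{i\equiv\nu\ ({\rm mod}\ 2)}2^{-i^2}\chi_i.
\]
These series converge with all derivatives. The functions $Q_\nu$ vanish to infinite order on $\Gamma:=\{P=0\}$ and are positive on $U:=\R^2\setminus\Gamma$.

We use Whitney's approximation theorem, in the form given in \cite[Theorem 1.6.5]{Nar}: if $Q\in C^\infty(U)$ and $\mu$ is continuous and positive on $U$, there is a real-analytic $R$ on $U$ with $\abs{\partial^\beta(R-Q)}<\mu$ wherever $\abs{\beta}\leq1/\mu$. Apply it to each $Q_\nu$ with $\mu=\frac12\min\{Q_1,Q_2\}$, and extend the resulting functions $R_\nu$ by zero on $\Gamma$. Near $\Gamma$, every derivative of $R_\nu-Q_\nu$ decays faster than any power of the distance to $\Gamma$. Hence $R_\nu\in C^\infty(\R^2)$, and
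\begin{equation}\label{comparable}
\tfrac12Q_\nu\leq R_\nu\leq2Q_\nu.
\end{equation}

\noindent{\it Proof of (i).} The Lie algebra generated by $X_1,X_2$ contains the fields $\sum_\nu(\partial^\beta\partial_yR_\nu)\,\partial_{\tau_\nu}$ for all multi-indices $\beta$. Suppose they fail to span the $\tau$-directions over a point of $U$. By analyticity, a nontrivial combination $c_1R_1+c_2R_2$ is then independent of $y$ on the component of $U$ containing that point. It tends to zero at $\Gamma$, so it vanishes on this component, and $R_1/R_2$ is constant there. But where $\abs{P}=r_j$ with $j$ odd, we have $Q_1\geq2^{-j^2}$ and $Q_2\leq2\cdot2^{-(j+1)^2}$. By \eqref{comparable} the ratio $R_1/R_2$ is unbounded on each component, a contradiction.

The Chow--Rashevskii theorem now connects any two points on the same side of $\Gamma\times\R^2$, and the flow of $X_2$ crosses this hypersurface at each of its points.

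\medskip\noindent{\it Proof of (ii).} The given curve satisfies \eqref{horiz} and has length $L$. Take any competitor of length at most $L$, parametrized by arclength. Its projection to the $(x,y)$-plane satisfies the hypotheses of Lemma \ref{estimate} with $z=0$, and the endpoint conditions give $\int R_\nu\,\dot x\,dt=0$ for $\nu=1,2$.

Suppose $\delta>0$. Let $j$ be as in \eqref{scale}, and choose $\nu\equiv j$ (mod $2$). Then $\chi_{j-1}$ does not occur in $Q_\nu$, so
\[
Q_\nu\geq2^{-j^2}\ \mbox{ on }\{\abs{P}\geq\delta/2\},\qquad Q_\nu\leq\sum_{i\geq j}2^{-i^2}\leq2\cdot2^{-j^2}\ \mbox{ on }\{\abs{P}\leq\delta\}.
\]
By \eqref{comparable}, Lemma \ref{estimate}(ii) with $g=R_\nu$ gives $1\leq1024\,\kappa$, which is false. Thus $\delta=0$, and by Lemma \ref{estimate}(i) the competitor is the given curve.
\end{proof}

\subsection{Vector fields of finite smoothness}

Finally, we keep the bracket condition and give up infinite differentiability. One density is now enough.

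\begin{thm}\label{finite}
Let $r\geq1$ be an integer and let $\kappa\leq8^{-r-4}$. There is a function $R\in C^r(\R^2)$ such that the vector fields
\[
X_1=\partial_x+\big(R(x,y)+z^{2r+2}\big)\partial_\tau,\qquad X_2=\partial_y,\qquad X_3=\partial_z
\]
on $\R^4$ have the curve $x\mapsto(x,f(x),0,0)$, $0\leq x\leq1$, parametrized by arclength, as the unique minimizer between its endpoints.
\end{thm}

\begin{rmrk}
These fields are bracket generating everywhere, in the sense that $({\rm ad}\,X_3)^{2r+2}X_1=(2r+2)!\,\partial_\tau$. This bracket is well defined because it involves only derivatives in $z$. The estimate \eqref{holder} also holds, with $s=2r+3$. Indeed, a square of side $h$ in the $(x,z)$-directions, drawn away from $\{z=0\}$, changes $\tau$ by at least $h^{2r+3}$, with a sign determined by its orientation. So Theorem \ref{main} becomes false if $C^\infty$ is replaced by any $C^r$ with no restriction on the step.
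\end{rmrk}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $R:=\sum_{i\geq0}r_i^{\,r+1}\chi_i$. The series converges in $C^r$, and $R=0$ on the graph. Take a competitor of length at most $L$, parametrized by arclength. Its projection to $(x,y,z)$-space satisfies the hypotheses of Lemma \ref{estimate}, and $\int g\,\dot x\,dt=0$ for $g=R+z^{2r+2}$.

Suppose $\delta>0$ and let $j$ be as in \eqref{scale}. Then $g\geq r_j^{\,r+1}$ where $\abs{P}\geq\delta/2$. Since $z^2\leq\delta<8r_j$, along the whole curve we have
\[
g\leq\sum_{i\geq j-1}r_i^{\,r+1}+\delta^{r+1}\leq2\,(8r_j)^{r+1}.
\]
Lemma \ref{estimate}(ii) gives $1\leq256\cdot8^{r+1}\kappa\leq\frac12$, a contradiction. Hence $\delta=0$, and Lemma \ref{estimate}(i) completes the proof.
\end{proof}

\end{document}
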